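\documentclass[a4paper,10pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\theoremstyle{definition}
\newtheorem{construction}[subsection]{Construction}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{notation}[subsection]{Notation}
\newtheorem{example}[subsection]{Example}
\newtheorem{remark}[subsection]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\type}{type}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mod}{Mod}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\F}{\mathbb F}
\newcommand{\La}{\Lambda}
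\newcommand{\hD}{\widehat D}
\newcommand{\DD}{\mathbb D}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\gen}[1]{\langle #1\rangle}
\numberwithin{equation}{subsection}
\setlist[enumerate,1]{(a)}
\setlist{nosep}

\begin{document}
\title{Support varieties and a thick subcategory theorem\\ for \'etale sheaves on Artin stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\cX$ be an Artin stack of finite presentation over an algebraically closed field in which the prime $\ell$ is invertible. We classify the thick tensor ideals of $D^b_c(\cX,\F_\ell)$, and the localizing tensor ideals of its ind-completion, in terms of the elementary abelian $\ell$-subgroups of the stabilizers. No hypothesis is made on the stabilizers, and $\cX$ need not be a quotient. We then let $\cX$ vary among stacks with separated diagonal, and determine all systems of thick subcategories stable under $f^*$ and $f_!$ for representable $f$. They correspond to the specialization-closed subsets of a single space, the union of the homogeneous spectra of the Dickson algebras, and each of them is stable under the six operations.
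\end{abstract}

\section*{Introduction}

Quillen \cite{Quillen} described the spectrum of the mod $\ell$ cohomology ring of a finite group in terms of its elementary abelian $\ell$-subgroups. This spectrum turned out to govern the whole category of representations. Alperin and Evens \cite{AE} and Avrunin and Scott \cite{AS} extended Quillen's results to the support varieties of modules. Benson, Carlson and Rickard \cite{BCR} showed that supports classify thick tensor ideals, and Benson, Iyengar and Krause \cite{BIK} showed that they classify localizing tensor ideals.

Illusie and Zheng \cite{IZ} proved analogues of Quillen's theorems for the \'etale cohomology of quotient stacks and of Deligne--Mumford stacks with finite inertia, and pointed to varieties of supports as the next subject. In this article we develop that theory, up to the classification theorems, for an arbitrary Artin stack $\cX$ of finite presentation over an algebraically closed field.

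We attach to $\cX$ a set $Q(\cX)$. A point of it is represented by a geometric point of $\cX$, an elementary abelian $\ell$-subgroup $A$ of its stabilizer, and a homogeneous prime ideal of $H^*(BA,\F_\ell)$. Every object of $D^b_c(\cX,\F_\ell)$, or of its ind-completion, has a support in $Q(\cX)$. Our first main result (Theorem~\ref{t.main}) says that taking supports gives bijections
\begin{align*}
\{\text{localizing tensor ideals of }\mathrm{Ind}\,D^b_c(\cX,\F_\ell)\}&\simeq\{\text{admissible subsets of }Q(\cX)\},\\
\{\text{thick tensor ideals of }D^b_c(\cX,\F_\ell)\}&\simeq\{\text{stable admissible subsets of }Q(\cX)\}.
\end{align*}
Here \emph{admissible} is an ind-constructibility condition in the direction of $\cX$, and \emph{stable} means closed under specialization of the prime ideal. In particular $Q(\cX)$ is the Balmer spectrum of $D^b_c(\cX,\F_\ell)$. In contrast with the case of finite groups, this category is not rigid, and not every subset of the spectrum is a support.

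Our second main result (Theorem~\ref{t.six}) treats all stacks with separated diagonal at once, in the spirit of the thick subcategory theorem of Hopkins and Smith \cite{HS}. Let $\fD_r$ be the homogeneous spectrum of the Dickson algebra $\F_\ell[t_1,\dots,t_r]^{\GL_r(\F_\ell)}$, and let $\fD=\bigcup_r\fD_r$. Every constructible complex has a \emph{type}, which is a closed subset of $\fD$. The systems of thick subcategories stable under $f^*$ and $f_!$, for representable $f$, are exactly those defined by bounding the type. They are automatically stable under Verdier duality, hence under all six operations. This yields a Smith theory for sheaves in every rank (Corollary~\ref{c.Smith}) and a relative form of the theorem of Alperin and Evens (Corollary~\ref{c.growth}). The hypothesis on the diagonal cannot be dropped (Example~\ref{e.nonsep}).

Besides finite groups, the closest earlier results are the following. For varieties, Gallauer \cite{Gallauer} showed in several theories of constructible sheaves that thick tensor ideals correspond to ind-constructible subsets. Modules over the cochains of the classifying space of a compact Lie group are treated in \cite{BG,BCHV}. Smith theory for constructible sheaves and a group of order $\ell$ is due to Treumann \cite{Treumann}, and to Riche and Williamson \cite{RW} in the \'etale setting. For perfect complexes of $\mathcal O$-modules on certain stacks, see \cite{Hall,Lau}.

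The proofs have two main inputs: the theorem of \cite{BIK} for elementary abelian groups, and the theorems of \cite{IZ} for the classifying stack of an algebraic group. We treat only coefficients in $\F_\ell$. Finite generation of $H^*(\cX,\F_\ell)$ for general $\cX$, which is asked about in \cite[Remark 8.4]{IZ}, is neither used nor proved.

Part~\ref{p.1} recalls the theory of supports for an elementary abelian group (Section~\ref{s.elem}) and extends it to families over a scheme (Section~\ref{s.fam}). In Part~\ref{p.2}, Section~\ref{s.supp} defines supports on a stack and states the classification theorem. Section~\ref{s.gen} provides generators for the derived category, and Section~\ref{s.proof} completes the proof. Section~\ref{s.six} deals with the six operations.

\subsection*{Conventions}
We fix an algebraically closed field $k$, a prime $\ell$ invertible in $k$, and an isomorphism $\mu_\ell(k)\simeq\mathbb Z/\ell$, and we put $\La=\F_\ell$. A \emph{stack} is an Artin stack of finite presentation over $k$, that is, quasi-separated and of finite type. Results proved over $k$ will also be applied over algebraically closed extensions $\Omega$ of $k$. All functors are derived.

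We write $D(\cX)$ for the stable $\infty$-category $D^b_c(\cX,\La)$. It is preserved by $\otimes$, $\cHom$, Verdier duality $\DD$, and by $f^*,f_*,f_!,f^!$ for representable $f$ \cite{LO,LZ}. We put $\hD(\cX)=\mathrm{Ind}\,D(\cX)$. The functors $\otimes$, $f^*$ and $f_!$ extend to $\hD$ by colimits, together with base change and the projection formula. If $Y$ is a scheme of finite type over $k$, then $\hD(Y)$ is the unbounded derived category of \'etale sheaves of $\La$-modules \cite[Proposition 6.4.8]{BS}. For a locally closed substack $\cZ$, we write $\La_\cZ$ for the constant sheaf on $\cZ$ extended by zero.

An \emph{ideal} is a triangulated subcategory stable under tensor product with arbitrary objects. It is \emph{thick} if it is closed under retracts, and \emph{localizing} if it is closed under direct sums. The localizing ideal generated by $K$ is denoted by $\gen K$. We use freely that a compact object in the localizing subcategory generated by a set of compact objects lies in the thick subcategory they generate \cite{Neeman}.

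\part{Preliminaries}\label{p.1}

\section{Supports for elementary abelian groups}\label{s.elem}

\begin{notation}\label{n.A}
Let $A$ be an elementary abelian $\ell$-group of rank $r$. We put $H_A=H^*(BA,\La)$, and let $V_A$ be the space of all homogeneous prime ideals of $H_A$. The first Chern classes of the characters of $A$ generate a polynomial subring $S=\La[t_1,\dots,t_r]$ of $H_A$, with $\deg t_i=2$. The $S$-module $H_A$ is finite and free, and $V_A$ is also the space of homogeneous primes of $S$.

The category $\hD(BA)$ is the homotopy category of complexes of injective $\La[A]$-modules. It does not change under algebraically closed extension of $k$. It is generated by $\La$, so all its localizing subcategories are ideals. We write $H^*(A,M)=\Hom^*(\La,M)$. To each $\fq\in V_A$ is attached a tensor idempotent object $\Gamma_\fq$, and one puts $\supp M=\{\fq\mid\Gamma_\fq\otimes M\ne0\}$.
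\end{notation}

\begin{theorem}[{\cite[Theorem 2.3, Sections 3 and 11]{BIK}}]\label{t.BIK}
Let $M,N\in\hD(BA)$.
\begin{enumerate}
\item The localizing subcategories of $\hD(BA)$ correspond bijectively to the subsets $T$ of $V_A$, by $T\mapsto\{M\mid\supp M\subset T\}$.
\item We have $\supp\Gamma_\fq=\{\fq\}$. Moreover, $\supp M\subset\{\fq\}$ if and only if $H^*(A,M)$ is $\fq$-local and $\fq$-torsion.
\item We have $\supp(M\otimes N)=\supp M\cap\supp N$.
\item For a subgroup $A'\subset A$, the support of $M|_{A'}$ is the inverse image of $\supp M$ under the closed embedding $V_{A'}\to V_A$.
\item If the $H_A$-module $H^*(A,M)$ is finitely generated, for example if $M\in D(BA)$, then $\supp M$ is the support of this module. Every closed subset of $V_A$ is the support of an object of $D(BA)$.
\end{enumerate}
\end{theorem}

By (b), inverting a homogeneous element $z\in H_A$ on $M$ removes from $\supp M$ exactly the primes containing $z$. An object $M$ of $D(BA)$ generates the same ideal as its dual $M^\vee$, so the two have the same support.

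\section{Families over a scheme}\label{s.fam}

In this section $Y$ is a scheme of finite type over $k$. A \emph{graded field} is a nonzero evenly graded commutative $\La$-algebra in which all nonzero homogeneous elements are invertible. We regard it as a differential graded algebra with zero differential. Our first lemma is a variant of the ghost lemma.

\begin{lemma}\label{l.ghost}
Assume that $Y$ is smooth, connected and affine, and let $\kappa$ be a graded field. Let $u\colon\kappa_Y\to N$ be a morphism of $\kappa$-modules in $\hD(Y)$ that is nonzero on every stalk. Then $\kappa_Y$ lies in the thick ideal of $\Mod_\kappa(\hD(Y))$ generated by $N$.
\end{lemma}

\begin{proof}
Let $v\colon I\to\kappa_Y$ be the fiber of $u$, and let $d=\dim Y$ and $n=2d+1$. Tensor products are taken over $\kappa$. Since $\kappa$ is a graded field, $u$ is injective on cohomology sheaves, so $v$ is zero on cohomology sheaves. By the K\"unneth formula on stalks, the same holds for $I^{\otimes i}\otimes v$. Thus $v^{\otimes n}$ is a composite of $n$ such morphisms.

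The spectral sequence $H^p_c(Y,\cH^q(-))\Rightarrow H^{p+q}_c(Y,-)$ is concentrated in the columns $0\le p\le2d$. Each of the $n$ morphisms raises the resulting filtration, so $H^*_c(Y,v^{\otimes n})=0$. By Poincar\'e duality, a morphism $I^{\otimes n}\to\kappa_Y$ is determined by the induced $\kappa$-linear map
\[H^*_c(Y,I^{\otimes n})\to H^*_c(Y,\kappa)\to\kappa[-2d].\]
Hence $v^{\otimes n}=0$, and $\kappa_Y$ is a retract of the cone of $v^{\otimes n}$. This cone is an iterated extension of the objects $I^{\otimes i}\otimes N$.
\end{proof}

In particular, for $Y$ as in the lemma,
\begin{equation}\label{e.finite}
\La_Y\in\gen{h_*\La}\quad\text{for every finite surjective morphism }h\colon Y'\to Y.
\end{equation}

\begin{lemma}\label{l.scheme}
Let $(Z_\alpha)$ be a family of locally closed subsets of $Y$. If the stalks of $N\in\hD(Y)$ vanish outside $\bigcup Z_\alpha$, then $N$ lies in the localizing ideal $\cN$ generated by the $\La_{Z_\alpha}$.
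\end{lemma}

\begin{proof}
There is a triangle $N'\to N\to N''$ with $N'\in\cN$ and $N''$ right orthogonal to $\cN$. The stalks of $N'$, hence those of $N''$, vanish outside $\bigcup Z_\alpha$. Suppose $N''\ne0$. Among the points where it has a nonzero stalk, choose a point $y$ whose closure $Z$ has maximal dimension. Then $y$ lies in some $Z_\alpha$. Replacing $Y$ by an open neighborhood of $y$, we may assume $Z\subset Z_\alpha$.

Let $i\colon Z\to Y$ be the inclusion and $j$ its complement. The image of $i_*$ lies in $\cN$, so $i^!N''=0$ and $N''\simeq j_*j^*N''$. The stalk of $R^pj_*j^*\cH^qN''$ at $y$ is the cohomology of $\cH^qN''$ on the punctured strict localization at $y$. This sheaf vanishes there by the choice of $y$. As $j_*$ has finite cohomological dimension, the stalk of $N''$ at $y$ is zero, a contradiction.
\end{proof}

\begin{construction}\label{c.modules}
Let $A$ be as in Notation~\ref{n.A}, let $R=R\Gamma(BA,\La)$, and let $q\colon BA\times Y\to Y$ be the projection. A constructible sheaf of $\La[A]$-modules has a finite filtration with trivial action on the graded pieces. Hence the image of $q^*$ generates $\hD(BA\times Y)$. The right adjoint $q_*$ is therefore conservative, and it preserves colimits because $q^*$ preserves compact objects. Moreover $q_*q^*N\simeq R\otimes N$, as one checks for constructible $N$. The Barr--Beck theorem \cite[Theorem 4.7.3.5]{HA} gives a $\hD(Y)$-linear equivalence
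\begin{equation}\label{e.modules}
\hD(BA\times Y)\simeq\Mod_R(\hD(Y)),
\end{equation}
compatible with pullback in $Y$. In particular, an object $K$ vanishes if its geometric stalks $K_y\in\hD(BA)$ vanish. We put
\[\supp K=\{(y,\fq)\in|Y|\times V_A\mid\fq\in\supp K_y\}.\]
\end{construction}

\begin{prop}\label{p.family}
Let $K,L\in\hD(BA\times Y)$.
\begin{enumerate}
\item If $(y,\fq)\in\supp K$, there is an irreducible locally closed subset $Z$ of $Y$ with generic point $y$ such that $\Gamma_\fq\boxtimes\La_Z\in\gen K$. In particular $Z\times\{\fq\}\subset\supp K$.
\item If $\supp L\subset\supp K$, then $L\in\gen K$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) For an immersion $i$ we have $i_!\gen{i^*K}\subset\gen K$. So we may assume that $Y$ is smooth, connected and affine, with generic point $y$.

As in \cite{BIK}, we pass to modules over a polynomial ring, where residue fields are available. The inclusion $S\subset H_A$ lifts to a morphism of associative algebras $S\to R$. Indeed, $S$ is a free associative algebra if $r=1$, and the general case follows by tensor product. Let $\kappa$ be the graded residue field of $S$ at $\fq$. We need three facts.
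\begin{enumerate}[(i)]
\item For $M\in\hD(BA)$, we have $\kappa\otimes_SM\ne0$ if and only if $\fq\in\supp M$.
\item The object $R\otimes_S\kappa$ of $\hD(BA)$ has support $\{\fq\}$.
\item The object $R\otimes_SK$ lies in $\gen K$.
\end{enumerate}

For (i), the kernel of $\kappa\otimes_S-$ is a localizing subcategory. By Theorem~\ref{t.BIK}(a), we may therefore assume $M=\Gamma_{\fq'}$. Its cohomology is nonzero, $\fq'$-local and $\fq'$-torsion. This gives $\kappa\otimes_SM=0$ for $\fq'\ne\fq$. For $\fq'=\fq$, note that $\kappa$ is the Koszul complex of the homogeneous localization $S_\fq$ on a regular sequence in $\fq$. The cone of an element of $\fq$ on a module with nonzero $\fq$-torsion cohomology again has nonzero $\fq$-torsion cohomology. So $\kappa\otimes_SM\ne0$.

Fact (ii) follows from Theorem~\ref{t.BIK}(b), since the cohomology of $R\otimes_S\kappa$ is $H_A\otimes_S\kappa$.

For (iii), identify $R$-bimodules with objects of $\hD(B(A\times A))$. The bimodules $R$ and $R\otimes_SR$ have cohomology $H_A$ and $H_A\otimes_SH_A$. These are finitely generated over $H_A\otimes H_A$ and have the same support, defined by the elements $t_i\otimes1-1\otimes t_i$. By Theorem~\ref{t.BIK}(a) and (e), $R\otimes_SR$ lies in the localizing subcategory generated by the bimodule $R$. Applying $-\otimes_RK$ gives (iii).

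Let $\cC$ consist of the objects $N$ of $\Mod_\kappa(\hD(Y))$ such that $R\otimes_SN\in\gen K$. It is a localizing subcategory stable under the action of $\hD(Y)$, hence an ideal. As $S$ is commutative, $N=\kappa\otimes_SK$ lies in the localizing subcategory generated by the $S$-module $K$. Thus $N\in\cC$ by (iii).

By (i), the generic stalk of $N$ is nonzero. So there are an \'etale morphism $g\colon W\to Y$, with $W$ connected, and a morphism $\kappa_W\to g^*N[n]$ that is nonzero at the generic point. It is then nonzero on every stalk, because a section of a sheaf vanishes on an open set. Shrinking $W$, we may assume that it is finite over a dense affine open subset $Z$ of $Y$. Lemma~\ref{l.ghost} and the projection formula give $g_!\kappa_W\in\cC$. By \eqref{e.finite} we get $\kappa\otimes\La_Z\in\cC$, which means that $(R\otimes_S\kappa)\boxtimes\La_Z\in\gen K$. We conclude by (ii) and Theorem~\ref{t.BIK}(a).

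(b) The $\Gamma_\fq$ generate $\hD(BA)$, so it suffices to show that $L'=\Gamma_\fq\otimes L$ lies in $\gen K$ for each $\fq$. By (a), the points $y$ with $(y,\fq)\in\supp K$ are covered by locally closed subsets $Z_\alpha$ such that $\Gamma_\fq\boxtimes\La_{Z_\alpha}\in\gen K$. The stalks of $q_*L'$ vanish at all other points. By Lemma~\ref{l.scheme}, $q_*L'$ lies in the localizing ideal generated by the $\La_{Z_\alpha}$. The bar resolution for \eqref{e.modules} shows that $L'$ lies in the localizing subcategory generated by $q^*q_*L'$. Hence $L'\simeq\Gamma_\fq\otimes L'$ lies in the localizing ideal generated by the $\Gamma_\fq\boxtimes\La_{Z_\alpha}$.
\end{proof}

\part{Main results}\label{p.2}

\section{Supports on Artin stacks}\label{s.supp}

The following points are a special case of the $\ell$-elementary points of \cite[Section 7]{IZ}.

\begin{definition}
An \emph{elementary point} of a stack $\cX$ is a representable $k$-morphism $s\colon BA_\Omega\to\cX$. Here $A$ is an elementary abelian $\ell$-group, $\Omega$ is an algebraically closed extension of $k$ of finite transcendence degree, and $BA_\Omega=BA\times\Spec\Omega$. An $\cX$-morphism $BA'_{\Omega'}\to BA_\Omega$ of elementary points determines an injection $A'\to A$, hence a closed embedding $V_{A'}\to V_A$. We put
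\[Q(\cX)=\varinjlim_{s\colon BA_\Omega\to\cX}V_A,\]
the colimit being taken in sets, and we write $[s,\fq]$ for the class of $\fq\in V_A$. The \emph{support} of $K\in\hD(\cX)$ is
\[\supp K=\{[s,\fq]\in Q(\cX)\mid\fq\in\supp s^*K\}.\]
The condition does not depend on the representative, by Theorem~\ref{t.BIK}(d). The support of a subcategory is the union of the supports of its objects.
\end{definition}

There is a natural map $Q(\cX)\to|\cX|$. A representable morphism $f\colon\cX\to\cY$ induces a map $Q(\cX)\to Q(\cY)$, again denoted by $f$. We have
\begin{equation}\label{e.formal}
\supp f^*L=f^{-1}(\supp L),\qquad\supp(K\otimes K')=\supp K\cap\supp K'.
\end{equation}
The objects with support in a given subset form a localizing ideal. For a scheme $Y$ we have $Q(BA\times Y)=|Y|\times V_A$, and we recover the support of Construction~\ref{c.modules}.

\begin{definition}
A \emph{chart} of $\cX$ is a representable morphism $f\colon BA\times Y\to\cX$, where $A$ is an elementary abelian $\ell$-group and $Y$ is a smooth connected affine $k$-scheme. We do not require $f$ to be flat. Let $\eta$ denote the generic point of $Y$. A subset $T$ of $Q(\cX)$ is called
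\begin{enumerate}
\item \emph{admissible} if, for every chart $f$ and every $\fq\in V_A$ with $f(\eta,\fq)\in T$, there is a dense open subset $Y'$ of $Y$ with $f(|Y'|\times\{\fq\})\subset T$;
\item \emph{stable} if $[s,\fq]\in T$ and $\fq\subset\fq'$ imply $[s,\fq']\in T$.
\end{enumerate}
\end{definition}

Here is our first main result.

\begin{theorem}\label{t.main}
Let $\cX$ be an Artin stack of finite presentation over $k$.
\begin{enumerate}
\item Taking supports gives a bijection from the localizing ideals of $\hD(\cX)$ to the admissible subsets of $Q(\cX)$. Its inverse sends $T$ to $\{K\in\hD(\cX)\mid\supp K\subset T\}$.
\item Taking supports gives a bijection from the thick ideals of $D(\cX)$ to the stable admissible subsets of $Q(\cX)$. Its inverse sends $T$ to $\{K\in D(\cX)\mid\supp K\subset T\}$.
\item The map $\xi\mapsto\cP_\xi=\{K\in D(\cX)\mid\xi\notin\supp K\}$ is a bijection from $Q(\cX)$ to the spectrum of $D(\cX)$ in the sense of \cite{Balmer}.
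\end{enumerate}
\end{theorem}

The proof occupies the next two sections.

\begin{example}\leavevmode
\begin{enumerate}
\item For a scheme $Y$ we have $Q(Y)=|Y|$, and the admissible subsets are the unions of locally closed subsets. Thus the generic point of a curve is not a support.
\item For an algebraic group $G$, the results of \cite[Section 11]{IZ} identify $Q(BG)$ with the set of homogeneous primes of $H^*(BG,\La)$.
\end{enumerate}
\end{example}

\section{Generators}\label{s.gen}

\begin{construction}\label{c.gerbe}
Let $x$ be a point of a stack $\cX$. The closure of $x$, with its reduced structure, has a dense open substack $\cZ$ that is a gerbe over an algebraic space $U$ \cite[06RC]{stacks}. After shrinking, $U$ is a smooth connected affine scheme. Let $\Omega$ be an algebraic closure of $k(U)$. Then $\cZ\times_U\Spec\Omega\simeq BG$ for a group scheme $G$ of finite type over $\Omega$.

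The scheme $\Spec\Omega$ is the filtered limit of smooth connected affine $k$-schemes $Y$ that are quasi-finite and dominant over $U$. By the standard limit theorems, $D(BG)$ is the filtered colimit of the categories $D(\cZ\times_UY)$. Let $A\subset G(\Omega)$ be an elementary abelian $\ell$-subgroup. The morphism $\pi\colon BA_\Omega\to BG$ spreads out, for some $Y$, to a representable $Y$-morphism $BA\times Y\to\cZ\times_UY$. We obtain in this way a chart $f\colon BA\times Y\to\cX$.

The morphism $\pi$ is the composite of a smooth morphism $BA_\Omega\to BG_{\mathrm{red}}$ and a universal homeomorphism. Hence $\pi^!\simeq\pi^*[2\dim G]$.
\end{construction}

For finite groups, the next lemma is a form of a theorem of Carlson \cite{Carlson}. Its relation with nilpotence is explained in \cite{MNN}.

\begin{lemma}\label{l.BG}
Let $G$ be a group scheme of finite type over $\Omega$. There are elementary abelian $\ell$-subgroups $A_1,\dots,A_m$ of $G$ such that the objects $\pi_{i!}\La$ generate $D(BG)$ as a thick ideal, where $\pi_i\colon BA_{i,\Omega}\to BG$.
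\end{lemma}

\begin{proof}
By Serre's theorem \cite[Corollary 5.3]{IZ}, there are finitely many conjugacy classes of elementary abelian $\ell$-subgroups. Let the $A_i$ represent them. Put $E=\bigoplus_i\pi_{i!}\pi_i^!\La$, and complete the counit to a triangle
\[E\to\La\xrightarrow{u}J.\]
The counit becomes a split epimorphism after applying $\pi_i^!$. Hence $\pi_i^*u=0$ for all $i$.

Choose $a$ such that $J[-a]$ is concentrated in positive degrees. Then $P=\bigoplus_{n\ge1}(J[-a])^{\otimes n}$ is a non-unital associative algebra in $D^+_c(BG,\La)$. By \cite[Theorem 6.17 (b)]{IZ}, the classes in $H^*(BG,P)$ that vanish on all elementary abelian $\ell$-subgroups form a nilpotent ideal. The class $u\in H^a(BG,P)$ is one of them, so $u^{\otimes n}\colon\La\to J^{\otimes n}$ is zero for some $n$. Thus $\La$ is a retract of the fiber of $u^{\otimes n}$, which is an iterated extension of the objects $J^{\otimes i}\otimes E$.
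\end{proof}

\begin{prop}\label{p.gen}
The objects $f_!\La$, where $f$ runs through the charts of $\cX$, generate $D(\cX)$ as a thick subcategory.
\end{prop}

\begin{proof}
Let $\cC$ be the localizing subcategory of $\hD(\cX)$ that they generate. For a chart $f\colon BA\times Y\to\cX$, the category $\hD(BA\times Y)$ is generated by the objects $q^*g_!\La$, where $g\colon W\to Y$ is \'etale and $W$ is connected and affine. Hence $\cC$ contains the image of $f_!$. By the projection formula, $\cC$ is an ideal. It remains to show that $\La\in\cC$.

By noetherian induction, it suffices to show that $\La_\cZ\in\cC$ in Construction~\ref{c.gerbe}, after shrinking $U$. Spread out the morphisms of Lemma~\ref{l.BG} to morphisms $f_i\colon BA_i\times Y\to\cZ\times_UY$. For $Y$ far enough in the system, $\La$ lies in the thick ideal of $D(\cZ\times_UY)$ generated by the $f_{i!}\La$. Shrinking $U$, we may assume that $h\colon Y\to U$ is finite and surjective. Taking the direct image with compact support to $\cX$, we find that $\cC$ contains the extension by zero of the pullback of $h_*\La$ to $\cZ$. By \eqref{e.finite}, it contains $\La_\cZ$.
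\end{proof}

\begin{cor}\label{c.gen}
There are finitely many charts $f_i$ of $\cX$ such that every $K\in\hD(\cX)$ lies in the thick subcategory generated by the objects $f_{i!}f_i^*K$.
\end{cor}

\begin{proof}
Choose the $f_i$ so that this holds for $K=\La$, and tensor with $K$.
\end{proof}

\section{Proof of the classification theorem}\label{s.proof}

We first show that an ideal is determined by its support. We then bound the support of a direct image, and use this bound to construct objects with small support.

\begin{prop}\label{p.ideal}
Let $K,L\in\hD(\cX)$. Then $\supp K$ is admissible, and $L\in\gen K$ if and only if $\supp L\subset\supp K$. In particular, an object with empty support is zero.
\end{prop}

\begin{proof}
The first assertion follows from Proposition~\ref{p.family}(a). In the second, the condition is clearly necessary. Assume that it holds. For every chart $f$ we have $f^*L\in\gen{f^*K}$, by \eqref{e.formal} and Proposition~\ref{p.family}(b). The projection formula gives $f_!f^*L\in\gen K$, and Corollary~\ref{c.gen} gives $L\in\gen K$.
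\end{proof}

\begin{prop}\label{p.push}
For a representable morphism $f\colon\cX\to\cY$ and $K\in\hD(\cX)$, we have $\supp f_!K\subset f(\supp K)$.
\end{prop}

\begin{proof}
Let $[s,\fq]\in\supp f_!K$, with $s\colon BA_\Omega\to\cY$. Put $\cX'=\cX\times_\cY BA_\Omega$, with projections $s'\colon\cX'\to\cX$ and $f'\colon\cX'\to BA_\Omega$. Then
\[0\ne\Gamma_\fq\otimes s^*f_!K\simeq f'_!(f'^*\Gamma_\fq\otimes s'^*K).\]
Apply Proposition~\ref{p.ideal} to the stack $\cX'$ over $\Omega$. We obtain a point $[t,\mathfrak r]$ in the supports of both $f'^*\Gamma_\fq$ and $s'^*K$. The point $[s't,\mathfrak r]$ lies in $\supp K$, and its image is $[sf't,\mathfrak r]=[s,\fq]$.
\end{proof}

\begin{cor}\label{c.constr}\leavevmode
\begin{enumerate}
\item The set $Q(\cX)$ is covered by the images of finitely many charts. In particular, the ranks of the elementary points of $\cX$ are bounded.
\item Let $K\in D(\cX)$ and let $f\colon BA\times Y\to\cX$ be a chart. Then $f^{-1}(\supp K)$ is a finite union of products of a locally closed subset of $Y$ and a closed subset of $V_A$.
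\end{enumerate}
\end{cor}

\begin{proof}
Since $\supp\La=Q(\cX)$, the charts of Corollary~\ref{c.gen} cover $Q(\cX)$. The Krull dimension of $H_A/\fq$ depends only on the point $[s,\fq]$, and it is the rank of $A$ when $\fq$ is minimal. This proves (a). For (b), choose a stratification of $Y$ with connected strata on which the cohomology sheaves of $f^*K$ are locally constant. The specialization maps show that the stalks along a stratum are isomorphic in $D(BA)$.
\end{proof}

\begin{lemma}\label{l.real}
Let $\xi\in Q(\cX)$ lie over $x\in|\cX|$. There are a chart $f\colon BA\times Y\to\cX$, a prime $\fq\in V_A$, and objects $M\in D(BA)$ and $M'\in\hD(BA)$ with the following properties, which persist when $Y$ is replaced by a dense affine open subset.
\begin{enumerate}
\item We have $\xi=f(\eta,\fq)$, and $\eta$ is the only point of $Y$ over $x$.
\item We have $\supp M=\overline{\{\fq\}}$ and $\supp M'=\{\fq\}$.
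\item The point $\xi$ lies in the supports of $f_!(M\boxtimes\La_Y)$ and of $f_!(M'\boxtimes\La_Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Construction~\ref{c.gerbe}. The conjugacy classes of elementary abelian $\ell$-subgroups of $G$ do not change under algebraically closed extension of $\Omega$ \cite[Corollary 5.3]{IZ}. So $\xi$ is represented by a subgroup $A\subset G(\Omega)$ and a prime $\fq\in V_A$. The chart $f$ obtained by spreading out $\pi\colon BA_\Omega\to BG$ satisfies (a).

Choose $M\in D(BA)$ with support $\overline{\{\fq\}}$. Let $\fp$ be the inverse image of $\fq$ in $H_G=H^*(BG,\La)$. Let $M'=M_\fp$ be obtained from $M$ by inverting the homogeneous elements of $H_G\smallsetminus\fp$. Its support consists of the primes containing $\fq$ and lying over $\fp$. Since $H_A$ is finite over $H_G$ \cite[Corollary 4.8]{IZ}, the only such prime is $\fq$. This proves (b).

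We have $\Hom^*(\pi_!M,\La)\simeq H^*(A,M^\vee)[2\dim G]$. The support of this $H_A$-module contains $\fq$, so its localization at $\fp$ is nonzero. Hence no homogeneous element of $H_G\smallsetminus\fp$ kills the identity of $\pi_!M$. As $\pi_!M$ is compact, it follows that
\[\pi_!M'\simeq\La_\fp\otimes\pi_!M\ne0.\]
By Propositions~\ref{p.ideal} and~\ref{p.push}, the support of $\pi_!M'$ is exactly $\{[\pi,\fq]\}$. By \eqref{e.formal}, this point also lies in $\supp\pi_!M$.

Finally, $Y\times_U\Spec\Omega$ is finite over $\Omega$ and has a tautological point. By base change, $\pi_!M$ is a direct summand of the pullback of $f_!(M\boxtimes\La_Y)$ to $BG$, and likewise for $M'$. This proves (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
(a) A localizing ideal with support $T$ contains a single object with support $T$, namely a suitable direct sum. By Proposition~\ref{p.ideal}, $T$ is admissible and the ideal consists of all objects supported in $T$.

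Conversely, let $T$ be admissible and let $\xi\in T$. In Lemma~\ref{l.real}, shrink $Y$ so that $f(|Y|\times\{\fq\})\subset T$. Then the support of $f_!(M'\boxtimes\La_Y)$ contains $\xi$, and it is contained in $T$ by Proposition~\ref{p.push}. Hence the objects supported in $T$ form an ideal with support exactly $T$.

(b) The support $T$ of a thick ideal $\cI$ is admissible, and it is stable by Theorem~\ref{t.BIK}(e). The localizing subcategory generated by $\cI$ is an ideal with support $T$, and its compact objects are those of $\cI$. By (a), $\cI$ consists of all objects of $D(\cX)$ supported in $T$. Conversely, for $T$ stable and admissible, we argue as in (a) with $M$ in place of $M'$.

(c) Each $\cP_\xi$ is a prime ideal by \eqref{e.formal}. Let $\cP$ be any prime ideal. The sets $\supp K\smallsetminus\supp L$, for $K\notin\cP$ and $L\in\cP$, are nonempty by (b), and their family is closed under finite intersections. Choose finitely many charts covering $Q(\cX)$, and give each $|Y_i|\times V_{A_i}$ the product of the constructible topologies. Their disjoint union is compact, and the inverse images of our sets are closed by Corollary~\ref{c.constr}. So the sets have a common point $\xi$, and $\cP=\cP_\xi$.

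Suppose $\cP_\xi=\cP_{\xi'}$. The sheaves $\La_\cZ$ show that $\xi$ and $\xi'$ lie over the same point of $\cX$. With the notation of Lemma~\ref{l.real}, $\xi'$ lies in the support of $f_!(M\boxtimes\La_Y)$. By Proposition~\ref{p.push}, $\xi'=f(\eta,\fq')$ with $\fq'\supset\fq$. So $\dim H_A/\fq'\le\dim H_A/\fq$, with equality only if $\fq'=\fq$. Exchanging the roles of $\xi$ and $\xi'$ gives equality, and therefore $\xi=\xi'$.
\end{proof}

For quotient stacks, our support refines the cohomological support variety. The following is the analogue of the theorem of Avrunin and Scott.

\begin{cor}
Let $\cX=[X/G]$, with $X$ an algebraic space of finite presentation and $G$ an algebraic group over $k$, and let $K\in D(\cX)$. Then the homogeneous support of the $H^*(\cX,\La)$-module $\Ext^*(K,K)$ is the image of $\supp K$ under the map $\rho\colon[s,\fq]\mapsto(s^*)^{-1}(\fq)$.
\end{cor}

\begin{proof}
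For a homogeneous prime $\fp$, we have $\Ext^*(K,K)_\fp\ne0$ if and only if $K_\fp\ne0$. By Proposition~\ref{p.ideal}, this means that $\rho(\xi)\subset\fp$ for some $\xi\in\supp K$. Each $H_A$ is finite over $H^*(\cX,\La)$ by \cite[Corollary 4.8]{IZ}, so $\rho(\supp K)$ is closed under specialization by going up.
\end{proof}

\section{The six operations}\label{s.six}

\begin{construction}\label{c.Dickson}
Let $A$ be elementary abelian of rank $r$. Taking the product over the characters $\chi$ of $A$, we have
\[e_A(z)=\prod_\chi\bigl(z+c_1(\chi)\bigr)=z^{\ell^r}+d_1z^{\ell^{r-1}}+\dots+d_rz.\]
By Dickson's theorem, $S^{\GL(A)}=\La[d_1,\dots,d_r]$. Let $\fD_r=V_A/\GL(A)$ be the space of homogeneous primes of this ring. The restriction of $e_A$ to a subgroup $A'$ of rank $r'$ is $e_{A'}^{[A:A']}$. It defines a closed embedding $\fD_{r'}\to\fD_r$, independent of the subgroup. We put
\[\fD=\bigcup_{r\ge0}\fD_r.\]
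The space $\fD_0$ is a point. For $r\ge1$, the stratum $\fD_r\smallsetminus\fD_{r-1}$ is the quotient by $\GL_r(\F_\ell)$ of Drinfeld's half-space, the complement of the rational hyperplanes in $\mathbb P^{r-1}_{\F_\ell}$.

The maps $V_A\to\fD$ define a map $\delta\colon Q(\cX)\to\fD$ for every stack $\cX$, compatible with representable morphisms. The \emph{type} of $K\in D(\cX)$ is
\[\type K=\delta(\supp K).\]
By Corollary~\ref{c.constr}, it is a closed subset of some $\fD_r$. For a subset $\Sigma$ of $\fD$ closed under specialization, we put $D_\Sigma(\cX)=\{K\in D(\cX)\mid\type K\subset\Sigma\}$.
\end{construction}

\begin{definition}
A \emph{thick system} $\cI$ assigns to each stack $\cX$ with separated diagonal a thick subcategory $\cI(\cX)$ of $D(\cX)$, in such a way that $f^*$ and $f_!$ preserve $\cI$ for every representable morphism $f$.
\end{definition}

Our second main result describes all of them.

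\begin{theorem}\label{t.six}\leavevmode
\begin{enumerate}
\item The map $\Sigma\mapsto D_\Sigma$ is a bijection from the subsets of $\fD$ closed under specialization to the thick systems.
\item Every thick system $\cI$ is stable under $\DD$, and under $f_*$ and $f^!$ for representable $f$. If $K\in\cI(\cX)$ and $L\in D(\cX)$, then $K\otimes L$, $\cHom(K,L)$ and $\cHom(L,K)$ lie in $\cI(\cX)$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t.six} (a)]
By \eqref{e.formal} and Proposition~\ref{p.push}, $D_\Sigma$ is a thick system. Its values on the stacks $BA$ determine $\Sigma$.

Let $\cI$ be a thick system. For $K\in\cI(\cX)$ and a chart $f$, we have $K\otimes f_!\La\simeq f_!f^*K\in\cI(\cX)$. By Proposition~\ref{p.gen}, $\cI(\cX)$ is an ideal.

Put $T_A=\supp\cI(BA)$, and let $\iota\colon BA'\to BA$ be induced by an injection. Stability under $\iota^*$ gives $\iota^{-1}(T_A)\subset T_{A'}$. Since $A$ is abelian, every $M\in D(BA')$ is a summand of $\iota^*\iota_!M$, which gives the opposite inclusion. This applies in particular to automorphisms of $A$. Hence the $T_A$ are the inverse images of a single subset $\Sigma$ of $\fD$. It is closed under specialization, because each $T_A$ is and $S$ is finite over $S^{\GL(A)}$.

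By Theorem~\ref{t.main}(b), it remains to show that $\supp\cI(\cX)=\delta^{-1}(\Sigma)$. Write $\xi\in Q(\cX)$ as $f(\eta,\fq)$, as in Lemma~\ref{l.real}. Suppose that $\xi\in\supp K$ with $K\in\cI(\cX)$. By admissibility, $\fq\in\supp(f^*K)_y$ for some closed point $y$ of $Y$. This stalk lies in $\cI(BA)$, so $\delta(\xi)\in\Sigma$. Conversely, if $\delta(\xi)\in\Sigma$, then the object $M$ of Lemma~\ref{l.real} lies in $\cI(BA)$. So $f_!(M\boxtimes\La_Y)$ lies in $\cI(\cX)$, and its support contains $\xi$.
\end{proof}

For (b), the difficulty is that a stalk of $\DD K$ depends on $K$ in a whole neighborhood. We therefore realize the Dickson invariants as cohomology classes on a smooth cover. The cover is a relative configuration space, as in \cite[6.6]{LMB}. For a related use of Dickson invariants in topology, see \cite{BK}.

\begin{lemma}\label{l.cover}
Let $\cX$ be a stack with separated diagonal, all of whose elementary points have rank at most $r$. There are a smooth representable morphism $w\colon\cW\to\cX$ and a homomorphism of graded rings $\La[d_1,\dots,d_r]\to H^*(\cW,\La)$ such that:
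\begin{enumerate}
\item every elementary point of $\cX$ lifts to $\cW$;
\item for every elementary point $BA_\Omega\to\cW$, the resulting homomorphism $\La[d_1,\dots,d_r]\to H_A$ induces $\delta\colon V_A\to\fD_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $n=\ell^r$. Choose a smooth surjection $X\to\cX$ from an affine scheme. Replacing $X$ by $X\times\mathbb A^1$, we may assume that its geometric fibers are infinite. This morphism is separated, because $X$ and the diagonal of $\cX$ are separated.

Let $\cW$ classify, over a scheme $T\to\cX$, the closed subspaces of $X\times_\cX T$ that are finite \'etale of degree $n$ over $T$. In the $n$-th fiber power of $X\times_\cX T$ over $T$, the complement of the partial diagonals is open, and $\cW\times_\cX T$ is its quotient by the free action of the symmetric group. Thus $w$ is smooth, representable and of finite presentation.

Consider an elementary point $BA_\Omega\to\cX$, with underlying geometric point $x$ and fiber $X_x$. An element of $X_x(\Omega)$ is a point of $X(\Omega)$ together with an isomorphism of its image with $x$. So $A$ acts freely on the infinite set $X_x(\Omega)$. A lift to $\cW$ is an $A$-stable subset with $n$ elements. One exists because $|A|$ divides $n$, which proves (a).

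The direct image of the structure sheaf of the universal subspace is a vector bundle $\mathcal E$ of rank $n$ on $\cW$. By the freeness just observed, its restriction to an elementary point is a multiple of the regular representation. Its Chern polynomial $\sum_jc_j(\mathcal E)z^{n-j}$ therefore restricts to $e_A(z)^{n/|A|}$. By Construction~\ref{c.Dickson}, the homomorphism $d_i\mapsto c_{\ell^r-\ell^{r-i}}(\mathcal E)$ satisfies (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.six} (b)]
Let $K\in D(\cX)$, and let $w$ be as in Lemma~\ref{l.cover}. By part (a) of that lemma, $\type w^*K=\type K$. Let $a\in\La[d_1,\dots,d_r]$ be homogeneous. By part (b), $a$ vanishes on $\type K$ if and only if $(w^*K)[a^{-1}]$ has empty support. By Proposition~\ref{p.ideal} and compactness, this means that $a$ acts nilpotently on $w^*K$.

In that case $a$ also acts nilpotently on $w^*\DD K\simeq\cHom(w^*K,w^*\omega_\cX)$, where $\omega_\cX$ is the dualizing complex. So $a$ vanishes on $\type\DD K$. Since $\type K$ is closed, we get $\type\DD K\subset\type K$. By (a), every thick system is thus stable under $\DD$. We have seen that it consists of ideals. The remaining assertions follow from
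\[f_*\simeq\DD f_!\DD,\qquad f^!\simeq\DD f^*\DD,\qquad\cHom(K,L)\simeq\DD(K\otimes\DD L).\qedhere\]
\end{proof}

\begin{example}\label{e.nonsep}
If the diagonal is not separated, $f_*$ can enlarge the type. Let $G$ be the quotient of the constant group scheme $\mathbb Z/\ell$ over $\mathbb A^1$ by the open subgroup that is trivial at $0$ and is the whole group elsewhere. Let $\cX=BG$. The projection $\cX\to\mathbb A^1$ is smooth, and it is an isomorphism over $\mathbb G_m$. Let $j\colon\mathbb G_m\to\cX$ be the resulting open immersion. By smooth base change, $j_*\La$ is pulled back from $\mathbb A^1$. Its restriction to the closed substack $B(\mathbb Z/\ell)$ is therefore $\La\oplus\La[-1]$. So the constant sheaf on $\mathbb G_m$ has type $\fD_0$, whereas $j_*\La$ has type $\fD_1$.
\end{example}

By Theorem~\ref{t.six}, for each $\Sigma$ the quotients $D(\cX)/D_\Sigma(\cX)$ inherit the six operations for representable morphisms of stacks with separated diagonal. For $r=1$, the next result recovers the localization theorem of \cite{Treumann,RW}.

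\begin{cor}\label{c.Smith}
Let $A$ be elementary abelian of rank $r\ge1$, and let $\Sigma=\fD_{r-1}$. For a separated scheme $X$ of finite type over $k$ with an action of $A$, restriction to the fixed points induces an equivalence
\[D([X/A])/D_\Sigma\xrightarrow{\ \sim\ }D(BA\times X^A)/D_\Sigma.\]
It commutes with duality and with the six operations for $A$-equivariant morphisms.
\end{cor}

\begin{proof}
Let $i\colon BA\times X^A\to[X/A]$ be the closed immersion and $j$ its complement. The stabilizers on the complement have rank less than $r$, so every object $j_!j^*K$ lies in $D_\Sigma$. Hence $i^*$ and $i_*$ induce inverse equivalences of the quotients. The first commutes with $\otimes$ and $f^*$, and the second commutes with $\DD$ and $f_!$. The other operations are composites of these.
\end{proof}

Finally, the type controls the growth of direct images along morphisms that are not representable. For nonzero $K\in D(\cX)$, define the \emph{complexity} of $K$ to be the dimension of the affine cone over $\type K$. It is the maximum of $\dim H_A/\fq$ over $[s,\fq]\in\supp K$.

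\begin{cor}\label{c.growth}
Let $\cX$ be a stack with separated diagonal, and let $p\colon\cX\to B$ be a morphism to a scheme of finite type over $k$. Let $K\in D(\cX)$ have complexity $c$. For every $L\in D(\cX)$, the stalks of $R^np_*\cHom(K,L)$ have dimension $O(n^{c-1})$, uniformly on $B$. If $c\ge1$, there is an $L$ for which the exponent cannot be lowered.
\end{cor}

\begin{proof}
Put $\Sigma=\type K$ and $N=\cHom(K,L)$, so that $N\in D_\Sigma(\cX)$. Apply Corollary~\ref{c.gen} to $\DD N$ and dualize. We find that $N$ lies in the thick subcategory generated by objects $f_*f^!N$, for finitely many charts $f\colon BA\times Y\to\cX$.

The morphism $pf$ factors through a representable morphism $h\colon BA\times Y\to BA\times B$. By Theorem~\ref{t.six}(b), $N'=h_*f^!N$ lies in $D_\Sigma(BA\times B)$. The stalk of $R^*p_*(f_*f^!N)$ at $b$ is $H^*(A,N'_b)$, a finite $H_A$-module of dimension at most $c$. The $N'_b$ fall into finitely many isomorphism classes. This proves the bound.

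By Corollary~\ref{c.constr}, there is an elementary point $s\colon BA\to\cX$ defined over $k$ such that $s^*K$ has complexity $c$. For $L=s_*\La$, the complex $p_*\cHom(K,L)$ is concentrated at one closed point. Its cohomology there is $H^*(A,(s^*K)^\vee)$, a finite $H_A$-module of dimension exactly $c$.
\end{proof}

\end{document}
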